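\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\tp}{\tilde p}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Resolution into antipeakons and peakons\\[1mm]
for entropy solutions of the Degasperis-Procesi equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip0.5cm
\noindent{\bf Abstract.} When a peakon of the Degasperis-Procesi equation meets an antipeakon, a shock forms and energy is lost. We prove that, nevertheless, every entropy solution with initial datum in $L^1\cap BV$ approaches a sum of decoupled antipeakons and peakons, strongly in $L^2\cap L^\infty$, as $t\to+\infty$. Nothing is assumed on the size of the datum or on the sign of its momentum. We also show that the peakon is stable under localized perturbations of any sign, but unstable in the energy space.

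\section{Introduction}

The Degasperis-Procesi equation (D-P),
$$u_t-u_{txx}=-4uu_x+3u_xu_{xx}+uu_{xxx},$$
was singled out in \cite{DP} and shown to be integrable in \cite{DHH}. Like the Camassa-Holm equation (C-H) of \cite{CH}, it models shallow water waves of moderate amplitude \cite{CL}. We use it in the form
\begin{equation}\label{DP}
u_t+\Bigl(\frac{u^2}2\Bigr)_x+\frac32h_x=0,\qquad h=(1-\partial_x^2)^{-1}u^2=\frac12e^{-|\cdot|}*u^2 .
\end{equation}
With $v=(4-\partial_x^2)^{-1}u$, smooth solutions conserve
$$M(u)=\frac12\int_\R u,\qquad E(u)=3\int_\R(4v^2+5v_x^2+v_{xx}^2),\qquad F(u)=\frac32\int_\R u^3 .$$
The energy $E$ is equivalent to $\|u\|_{L^2}^2$. Both equations have the solitary waves
$$\varphi_c(x-ct)=c\,e^{-|x-ct|},$$
called peakons for $c>0$ and antipeakons for $c<0$. On $\varphi_c$, the functionals $M,E,F$ take the values $c,c^2,c^3$.

For (C-H), Constantin and Strauss \cite{CS} proved that the peakon is orbitally stable, and El Dika and Molinet \cite{EM} did the same for trains with the antipeakons to the left of the peakons. This ordering prevents collisions. Behind such results lies the conjecture that an arbitrary solution eventually becomes an ordered train. For conservative solutions of (C-H) with finite momentum this can be reached by inverse spectral theory, see Eckhardt and Teschl \cite{ET}.

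For (D-P) much less is known. Lin and Liu \cite{LL} proved the orbital stability of the peakon when the momentum $m=u-u_{xx}$ is nonnegative. In the same class, Kabakouala \cite{Ka} treated trains, and Molinet \cite{Mo2}, extending \cite{Mo1}, proved asymptotic stability. The antipeakon-peakon profile is studied in \cite{KM,Kh}, for perturbations whose negative momentum lies to the left of their positive momentum. Pure multipeakons are known explicitly \cite{LS}. All these works concern solutions that never break. Their sign conditions are very restrictive: Luo, Ye and Yin \cite{LYY} recently showed that a smooth solution breaks as soon as some positive momentum lies to the left of some negative momentum. In contrast with (C-H), the solution itself can then become discontinuous \cite{Lu,SZ}. Shocks dissipate energy, so the invariants on which both the variational and the spectral methods rest are lost.

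In this paper we determine the long time behavior on the line for data of arbitrary size and sign, shocks included. (For periodic entropy solutions, see \cite{CK2}.) A weak solution of \eqref{DP} is an {\it entropy solution} if
$$\eta(u)_t+q(u)_x+\tfrac32\eta'(u)h_x\le0$$
for all convex $\eta\in C^2(\R)$, where $q'(u)=u\eta'(u)$. The Cauchy problem was solved by Coclite and Karlsen.

\begin{theorem}[\cite{CK1}]\label{wp}
For $u_0\in L^1(\R)\cap BV(\R)$ there is a unique entropy solution $u\in C(\R_+;L^1)\cap L^\infty_{loc}(\R_+;BV)$ with $u(0)=u_0$. On $[0,T]$, two such solutions satisfy $\|u(t)-\bar u(t)\|_{L^1}\le e^{Ct}\|u_0-\bar u_0\|_{L^1}$, where $C$ depends only on their sup norms.
\end{theorem}

Our main result is soliton resolution for all these solutions.

\begin{theorem}\label{main}
Let $u$ be the entropy solution with datum $u_0\in L^1(\R)\cap BV(\R)$. There are an at most countable, possibly empty, family of nonzero velocities $c_j$ with $\sum_j|c_j|<\infty$, and functions $x_j(t)$, such that
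\begin{equation}\label{res}
\lim_{t\to+\infty}\Bigl\|u(t)-\sum_j\varphi_{c_j}(\cdot-x_j(t))\Bigr\|_{L^2(\R)\cap L^\infty(\R)}=0
\end{equation}
and
\begin{equation}\label{pos}
\frac{x_j(t)}t\to c_j,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j).
\end{equation}
In particular $E(u(t))\to\sum_jc_j^2$.
\end{theorem}

Thus the shocks fade away, and all the energy that they have not dissipated ends up in solitary waves.

\begin{rem}
The family can be empty, as the shockpeakon $-(1+t)^{-1}{\rm sgn}(x)e^{-|x|}$ of \cite{Lu} shows. Our proof does not use the Lax pair and does not compute the $c_j$. We do not claim that they are distinct, nor that \eqref{res} holds in $L^1$.
\end{rem}

Compactly supported data always emit waves in both directions.

\begin{cor}\label{emit}
If $u_0\ne0$ has compact support, then at least one $c_j$ is positive and at least one is negative.
\end{cor}

We can also decide whether the sign conditions of \cite{LL,KM} are needed for the stability of the peakon.

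\begin{cor}\label{stab}
{\rm(i)} Let $u_0\in L^1\cap BV$, $s\ge0$ and $\ep>0$. There is $w\in C_c^\infty(\R)$ with $\|w\|_{H^s}\le\ep$ such that the entropy solution with datum $u_0+w$ satisfies $\limsup_{t\to+\infty}\sup_xu(t,x)\le\ep$. In particular every peakon, and every ordered train of antipeakons and peakons, is orbitally unstable in $L^2$.

{\rm(ii)} Let $c,R,\ep>0$. There is $\delta>0$ such that, if $w\in L^1\cap BV$ vanishes on $(R,\infty)$ and $\|w\|_{L^1\cap L^\infty}\le\delta$, the entropy solution with datum $\varphi_c+w$ satisfies
$$\sup_{t\ge0}\ \inf_{z\in\R}\|u(t)-\varphi_c(\cdot-z)\|_{L^2}\le\ep .$$
\end{cor}

Section \ref{sketch} describes the argument. Theorem \ref{main} is proved in Section \ref{proof} and the corollaries in Section \ref{cors}.

\section{Sketch of the proof}\label{sketch}

We work with the functions
$$k=6v-3v_x,\qquad g=k-u,\qquad \tg=6v+3v_x-u .$$
Lin and Liu \cite{LL} used $g$ and $\tg$ at a fixed time to compare $E$ and $F$. For a peakon, $g$ vanishes to the left of the crest and $\tg$ vanishes to its right. We also set
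$$S(x)=\int_{-\infty}^xe^{s-x}g^2(s)\,ds,\qquad \tilde S(x)=\int_x^\infty e^{x-s}\tg^2(s)\,ds,$$
$$p=\tfrac12g^2+\tfrac32S,\qquad \tp=\tfrac12\tg^2+\tfrac32\tilde S,$$
and we denote by $\Theta,\Gamma,\tilde\Gamma$ the primitives of $v,g,\tg$ that vanish at $-\infty$. Along a characteristic $y(t)$ we shall see that
\begin{equation}\label{key}
\frac d{dt}(e^yg)=e^yp,\qquad \frac d{dt}(e^{-y}\tg)=-e^{-y}\tp,\qquad \frac{d\Gamma}{dt}=-p,\qquad \frac{d\tilde\Gamma}{dt}=-\tp .
\end{equation}
Quantities whose sign propagates along characteristics are also the basis of the breaking criterion of \cite{LYY} for strong solutions. What matters here is that \eqref{key} contains no derivative of $u$, so that it survives the formation of shocks. The proof then has four steps.

First, a Lyapunov function built from \eqref{key} limits how far a local minimum of $\Theta$ can sink. It follows that the solution sorts itself by sign, and that no energy remains in waves of vanishing amplitude.

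Second, the total dissipation is finite, so the limits of late translates of $u$ are shock-free solutions defined for all times. Averaging in time gives a translation invariant measure on these limits. For almost every limit on the right half-line, the support of $g$ has a left edge, along which the amplitude is monotone. This is modelled on Molinet's study of the edge of the support of $m$ in \cite{Mo1,Mo2}. We have neither his localization hypothesis nor a sign for $m$, and use instead the mass transport principle of probability theory (see \cite{BLPS}). This gives resolution for most times.

Third, a virial identity involving $M$, $E$ and $F$, together with a rigidity theorem, extends the resolution to all times.

Finally, almost monotonicity of the localized energy, as in \cite{MMT,EM}, prevents the velocities from drifting.

\section{Resolution into antipeakons and peakons}\label{proof}

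We write $f_\pm\ge0$ for the positive and negative parts of $f$, and $f(x\pm)$ for its one-sided limits. Constants may depend on the solution but not on time. The mirror image $\check u(t,x)=-u(t,-x)$ is again an entropy solution. This symmetry exchanges $(g,p,\Gamma)$ with $(-\tg,\tp,\tilde\Gamma)$, up to an additive constant in the last entry.

\subsection{Balance laws and uniform bounds}

From $v_{xx}=4v-u$ we get
\begin{gather}
g=v_{xx}-3v_x+2v,\qquad \tg=g+6v_x,\qquad u=6v-\tfrac12(g+\tg),\label{id1}\\
\Gamma=2\Theta-3v+v_x,\qquad\tilde\Gamma=\Gamma+6v,\qquad k_x=3u-2k=k-3g,\label{id2}\\
k(x)=3\int_x^\infty e^{x-s}g\,ds,\qquad v(x)=\frac13\int_x^\infty e^{2(x-s)}k\,ds,\label{id3}\\
g^2=u^2-\tfrac13(1+\partial_x)k^2,\qquad S=h-h_x-\tfrac13k^2 .\label{id4}
\end{gather}
Equation \eqref{DP} reads $u_t=-\frac12(4-\partial_x^2)h_x$. Hence
\begin{equation}\label{time}
\Theta_t=-\tfrac12h,\qquad k_t=-3h_x+\tfrac32(h-u^2),\qquad \Gamma_t=\tfrac12(u^2-k^2)-\tfrac32S=-ug-p .
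\end{equation}
In particular $\Theta_\infty:=\Theta(t,+\infty)$ does not depend on $t$. We use the following densities and fluxes for $M,E,F$:
$$\begin{array}{ll}
\rho_1=2v,& j_1=h,\\[1mm]
\rho_2=3g^2,& j_2=3ug^2+g^3+3kS,\\[1mm]
\rho_3=\frac32u^3,\qquad& j_3=\frac98u^4+\frac{27}8(h^2-h_x^2).
\end{array}$$
Since $k^2+S+|h_x|\le Ch$, for bounded $u$ we have
\begin{equation}\label{cubic}
|j_2|+|\rho_3|+|j_3|\le C(|u|+\sqrt h)(u^2+h).
\end{equation}

\begin{lem}\label{basic}
We have $\partial_t\rho_i+\partial_xj_i=-D_i$, where $D_1=0$, $D_2$ is a finite nonnegative measure on $(0,\infty)\times\R$, and $|D_3|\le CD_2$. The production of any $C^2$ entropy is dominated by a multiple of $D_2$. Moreover
\begin{equation}\label{bounds}
\|u(t)\|_{L^2\cap L^\infty}\le C,\qquad u_x\le\frac1t+C,
\end{equation}
with $C$ depending only on $\|u_0\|_{L^2\cap L^\infty}$.
\end{lem}
\pf The first law follows from \eqref{time}. Let $D=-(u^2)_t-\frac23(u^3)_x-3uh_x\ge0$. By \eqref{id2} and \eqref{time},
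$$(u^2-\tfrac13k^2)_t+(\tfrac23u^3+kh_x)_x=-D .$$
By \eqref{id4}, the flux of $g^2$ is therefore
$$\tfrac23u^3+kh_x+\tfrac23kk_t=\tfrac23u^3-ku^2+\tfrac13k^3+kS=\tfrac13j_2 .$$
So $D_2=3D$ has mass at most $E(u_0)$, and $E(u(t))$ is nonincreasing. This bounds $\|u(t)\|_{L^2}$ and $\|h_x\|_{L^\infty}$, and hence $\|u(t)\|_{L^\infty}$ for $t\le1$.

Let $A$ be the sup norm of $u$ on $[0,T]\times\R$. The source $f=-\frac32h_x$ satisfies $f_x=\frac32(u^2-h)\le(2A)^2$. Oleinik's estimate for the forced Burgers equation then gives $u_x\le1/t+2A$ for $t\le T$. Comparison with a linear function shows that
\begin{equation}\label{interp}
w_x\le L\quad\Longrightarrow\quad\|w\|_{L^\infty}^3\le3L\|w\|_{L^2}^2 .
\end{equation}
Thus $A^3\le C(1+A)$, which proves \eqref{bounds}.

For $\eta\in C^2$, both functions $Cu^2\pm\eta$ are convex on the range of $u$ if $C$ is large. This gives the domination. The third law is the case $\eta=\frac32u^3$, since $u^2h_x=\frac12(h^2-h_x^2)_x$. \qed

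By \eqref{bounds} and the equation, for $t\ge1$ the function $u(t)$ is bounded in $BV(I)$ and is Lipschitz in time with values in $L^1(I)$, uniformly over unit intervals $I$.

\subsection{Monotonicity along characteristics}

For $t>0$ the jumps of $u$ are downward, so those of $g$ and $\tg$ are upward. We recall the following facts from Dafermos' theory \cite{Da}. They are obtained by integrating the equation over thin strips on each side of a curve, for which the continuity of the source suffices; compare \cite{GN}. For $T>0$, $x\in\R$ and either choice of sign, there is a curve $y\in C^2([0,T])$ with $y(T)=x$, $\dot y(T)=u(T,x\pm)$ and
$$\ddot y=-\tfrac32h_x(t,y),\qquad \dot y(t)=u(t,y(t)-)=u(t,y(t)+)\qquad(0<t<T).$$
Moreover $\dot y(0)$ lies between the values $u_0(y(0)\pm)$. We call $y$ a {\it characteristic} and $y(0)$ its {\it foot}. Characteristics with different endpoints at time $T$ do not meet for $t>0$, so their feet are ordered. Along a characteristic, $u$ always means $\dot y$, also at the endpoints.

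\begin{lem}\label{char}
The identities \eqref{key} hold along every characteristic.
\end{lem}
\pf Averaging $k$ and $\Gamma$ over $[y(t),y(t)+\delta]$ and letting $\delta\to0$ justifies the chain rule. Thus $\dot\Gamma=\Gamma_t+ug=-p$. By \eqref{id2}, \eqref{id4} and \eqref{time},
$$\dot g=k_t+uk_x+\tfrac32h_x=\tfrac32S+\tfrac12k^2+\tfrac32u^2-2uk=p-ug .$$
The other two identities follow by symmetry. \qed

Define
$$\omega(x)=\mathop{\rm ess\,sup}_{s\in\R}\,e^{-|x-s|/2}|u_0(s)| .$$
Then $\omega(x)\le e^{|x-s|/2}\omega(s)$, and $\omega\in L^1$ because $u_0\in L^1\cap BV$. At $t=0$ the functions $u,v,v_x,g,\tg$ are bounded by $C\omega$. The constants in the next two lemmas are absolute.

\begin{lem}\label{lyap}
Let $y$ be a characteristic along which $g\le0\le\tg$ at time $T$, and let $y_0=y(0)$. Then
$$|\Theta(T,y(T))-\Theta(0,y_0)|+|v(T,y(T))|\le C\omega(y_0),$$
$$\int_{y(T)}^\infty g^2(T,x)\,dx\le\int_{y_0}^\infty g^2(0,x)\,dx+C\omega(y_0)^2 .$$
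\end{lem}
\pf By \eqref{key}, $\alpha=-g$ and $\beta=\tg$ are nonnegative along $y$ on $[0,T]$. Put $V=6v$, $r=\alpha+V$ and $l=\beta-V$. Then $r+l=\alpha+\beta=6v_x$, $r-l=2u$ and $-l\le V\le r$. From \eqref{key},
$$\dot V=p-\tp,\qquad \dot r=-\tp-u\alpha,\qquad \dot l=-p+u\beta .$$
Let $N=\max(r,l)=|u|+3v_x$ and
$$\Lambda=6N+2\bigl(\min(r,l)\bigr)_+-|V| .$$
Since $|V|\le N$, we have $5N\le\Lambda\le8N$. We claim that
\begin{equation}\label{Lam}
\dot\Lambda\le-p-\tp\qquad\mbox{for a.e. }t.
\end{equation}
By symmetry it suffices to consider times at which $u\ge0$, that is $r\ge l$. If $l<0$, then $V>0$ and $\dot\Lambda=-6(\tp+u\alpha)-p+\tp$, which gives \eqref{Lam}. If $l\ge0$, then $2u\le\alpha+\beta$. So either $\beta\le\alpha$ or $u\le\beta$. As $\beta^2\le2\tp$, in both cases $u\beta\le2(\tp+u\alpha)$. Hence
$$\dot\Lambda\le-6(\tp+u\alpha)-2p+4(\tp+u\alpha)+p+\tp\le-p-\tp .$$

It follows that $\sup_{[0,T]}N+\int_0^T(p+\tp)\,dt\le C\omega(y_0)$. The first estimate now follows from $2\Theta=\Gamma+3v-v_x$ and $\dot\Gamma=-p$. For the second, Lemma \ref{basic} shows that the flux of $g^2$ through $y$ is $\frac13g^3+kS\le CNp$. \qed

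We call $z$ a {\it turning point} at time $T$ if $v(T,z)=0\le v_x(T,z)$. Every local minimum of $\Theta(T,\cdot)$ is a turning point.

\begin{lem}\label{turn}
To each turning point $z$ one can attach a characteristic $y$ as in Lemma \ref{lyap} such that $v_x\ge2|v|$, at time $T$, on the closed interval between $z$ and $z^*:=y(T)$. In particular
\begin{equation}\label{level}
|\Theta(T,z)-\Theta(0,y(0))|\le C_0\,\omega(y(0)).
\end{equation}
\end{lem}
\pf Suppose that $g(z+)>0$, and let $z^*=\inf\{x>z:g(x-)\le0\}$. This is finite by \eqref{id3}, because $k(z)=-3v_x(z)\le0$. Since $g$ only jumps upward, $g(z^*-)=0$. On $[z,z^*]$ the function $e^{-x}k$ decreases, so $k\le0$, that is $v_x\ge2v$. Hence $v\ge0$ there. Finally $\tg(z^*-)=6v_x(z^*)\ge0$, and we take the characteristic ending at $z^*-$.

The case $\tg(z-)<0$ is symmetric. In the remaining case $g(z-)\le0\le\tg(z-)$, and we take $z^*=z$. In all cases $|\Theta(z^*)-\Theta(z)|\le\frac12|v(z^*)|$, so Lemma \ref{lyap} gives \eqref{level}. \qed

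\subsection{Separation of the signs}

\begin{pro}\label{sort}
{\rm(i)} We have $\sup_x\int_0^\infty h(t,x)\,dt<\infty$. As $t\to\infty$, $u(t)\to0$ locally uniformly, and $\Theta(t,x)$ decreases to a constant $\Theta_*$.

{\rm(ii)} There is $b=b(t)\in[0,+\infty]$ such that $\int_0^b|u(t)|\,dx\le C$ and, as $t\to\infty$,
\begin{equation}\label{small}
\int_0^bv_-\,dx+\int_b^\infty(u^2+v^2)\,dx+\sup_{b\le x\le+\infty}|\Theta(t,x)-\Theta_\infty|\longrightarrow0 .
\end{equation}
\end{pro}
\pf The infimum of $\Theta(T,\cdot)$ is attained at a turning point or at $\pm\infty$. So \eqref{level} gives
\begin{equation}\label{lower}
\Theta(T,x)\ge\inf_{s\in\R}\bigl(\Theta(0,s)-C_0\omega(s)\bigr).
\end{equation}
Since $\Theta_t=-h/2$, the bound on $\int h\,dt$ follows. The function $h(\cdot,0)$ is Lipschitz for $t\ge1$, so it tends to $0$. Thus $u(t)\to0$ in $L^2_{loc}$, and locally uniformly by \eqref{bounds}. Then $\Theta_x=v\to0$ locally uniformly, which proves (i). Note that $\Gamma(t,0)\to2\Theta_*$.

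For (ii), fix $\ep\in(0,1)$ and $R>0$ with $\int_R^\infty\omega\le\ep$. Then $\omega\le\ep$ on $[R,\infty)$. Using $\Theta_t\le0$ for $x\ge R$, and (i) with $\Theta_*\le\Theta_\infty$ on $[0,R]$, we get for large $T$
\begin{equation}\label{upper}
\Theta(T,x)\le\Theta_\infty+C\ep\qquad(x\ge0).
\end{equation}
Call a turning point $z\ge0$ {\it near} if the attached characteristic has its foot in $(-\infty,R]$, and {\it far} otherwise.

\medskip\noindent{\it Step 1. As $T\to\infty$, $\int_0^z|v(T)|\to0$ uniformly over near points $z$.}
We first show that $\int_0^{z^*}g_+=o(1)$ when $z^*>0$. Characteristics ending to the left of $z^*$ have their feet in $(-\infty,R]$. So \eqref{key} gives $g(T,x)\ge-Ce^{R-x}$ for $x<z^*$, and $\int_0^{z^*}g_-=o(1)$ by (i) and dominated convergence.

Along the attached characteristic, $g\le0$ at time $T$, so $\int_0^Te^yp\,dt\le Ce^R$. Hence there is $s\in[T/2,T]$ with
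$$\int_{-\infty}^{y(s)}e^xg^2(s,x)\,dx\le Ce^R/T .$$
If $y(s)\ge0$, the Cauchy-Schwarz inequality gives $\Gamma(s,y(s))\le\Gamma(s,0)+o(1)$. If $y(s)<0$, we replace $s$ by a later time at which $y=0$. As $\Gamma$ decreases along $y$,
$$\int_0^{z^*}g(T,x)\,dx\le\Gamma(s,y(s))-\Gamma(T,0)\le o(1).$$
Thus $\int_0^{z^*}g_+=o(1)$.

Now $k\le0$ between $z$ and $z^*$. Hence $k(x)\le3\int_x^{z^*}e^{x-s}g_+\,ds$ for $x\le z^*$, and $\int_0^zk_+=o(1)$ whatever the sign of $z^*$. Since $v(x)=\frac13\int_x^ze^{2(x-s)}k\,ds$, we get $\int_0^zv_+=o(1)$. Finally $\int_0^zv\ge\Theta_*-\Theta(T,0)=o(1)$.

\medskip\noindent{\it Step 2. Choice of $b$.}
At a far point, Lemmas \ref{lyap} and \ref{turn} give
\begin{equation}\label{far}
\Theta(T,z)\ge\Theta_\infty-C\ep,\qquad\int_{z^*}^\infty g^2(T,x)\,dx\le C\ep .
\end{equation}
Let $z_1$ be the supremum of the near points, with $z_1=0$ if there is none. Let $z_2$ be the infimum of the turning points in $(z_1,\infty)$, with $z_2=\infty$ if there is none. All these turning points are far. By looking at the minimum of $\Theta$ on $[z_2,+\infty]$, we see that $\Theta\ge\Theta_\infty-C\ep$ on that interval.

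On $(z_1,z_2)$ every zero of $v$ has $v_x<0$. So $\{v<0\}$ meets $(z_1,z_2)$ at most in an interval ending at $z_2$, and \eqref{upper} gives $\int_{z_1}^{z_2}v_-\le C\ep$. By Step 1, $\int_0^{z_1}|v|=o(1)$.

If $z_2=\infty$, take $b=\infty$. Otherwise choose a far point $z\in[z_2,z_2+\ep]$ and take $b=\max(z,z^*)$. Then $v\ge0$ on $[z,b]$. By \eqref{far} and \eqref{id3}, $\int_b^\infty(u^2+v^2)\le C\ep$. So the left side of \eqref{small} is at most $C\ep$ for large $T$. Letting $\ep$ tend slowly to $0$ gives \eqref{small}. In particular,
\begin{equation}\label{vL1}
\int_0^b|v|=\Theta(T,b)-\Theta(T,0)+2\int_0^bv_-\le C .
\end{equation}

\noindent{\it Step 3. From $v$ to $u$.}
Fix $x$. Since feet are ordered, there is $z\in[x,x+1]$ such that the characteristics ending in $(x,z)$ have feet $\le x$, and those ending in $(z,x+1)$ have feet $\ge x$. By \eqref{key} and the slow variation of $\omega$,
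$$g\ge-C\omega(x)\ \mbox{ on }(x,z),\qquad\tg\le C\omega(x)\ \mbox{ on }(z,x+1).$$
If $x<z<x+1$, then also $6v_x(z)\le\tg(z+)-g(z-)\le C\omega(x)$. By \eqref{id1}, up to errors $O(\omega(x)+|v|+|v_x|)$, the function $|v_{xx}|$ equals $v_{xx}$ on $(x,z)$ and $-v_{xx}$ on $(z,x+1)$. Therefore
$$\int_x^{x+1}|v_{xx}|\le C\Bigl(\omega(x)+|v_x(x)|+|v_x(x+1)|+\int_x^{x+1}(|v|+|v_x|)\Bigr).$$
We may assume $b\ge2$. Integrating over $0<x<b-1$ and using \eqref{bounds} near the endpoints, we get $\int_0^b|v_{xx}|\le C+C\int_0^b(|v|+|v_x|)$. The term $v_x$ is absorbed by interpolation, and \eqref{vL1} gives $\int_0^b|u|\le C$. \qed

Applying the proposition to $u$ and $\check u$, we can write
\begin{equation}\label{split}
u(t)=u_1(t)+u_2(t),\qquad\|u_1(t)\|_{L^1}\le C,\qquad\|u_2(t)\|_{L^2}\to0 .
\end{equation}

\subsection{Localized estimates and limit solutions}

Let $\W$ be the set of bounded Lipschitz solutions $U$ of \eqref{DP} on $\R^2$ such that $\sup_t\|U(t)\|_{L^1}<\infty$ and $v\ge0$. We keep the letters $v,g,h,\dots$ for the functions built from $U$. These solutions conserve $M,E,F$, and their characteristics are the global solutions of $\dot y=U(t,y)$. The set $\W$ is invariant under translations and under $U(t,x)\mapsto U(-t,-x)$. Since $0\le\Theta\le M(U)/2$,
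\begin{equation}\label{kato}
\int_\R h(t,x)\,dt\le M(U).
\end{equation}

We call an entropy solution on $\R_+$ with values in $L^1$ {\it sorted} if it and its mirror image satisfy the conclusions of Lemma \ref{basic} and Proposition \ref{sort}. The solution of Theorem \ref{main} is sorted. So is every $U\in\W$. Indeed (i) follows from \eqref{kato}, with $\Theta_*=0$. Then (ii) holds with $b=\infty$ for $U$, and also for $\check U$ because $\int_{-\infty}^0v=\Theta(t,0)\to0$. {\bf From now until the end of Subsection \ref{secrig}, $u$ is any sorted solution.}

Let $\Psi(x)=(1+e^{-x/2})^{-1}$. Since $|\Psi''|\le\frac12\Psi'$, formula \eqref{id3} shows that every translate $\psi$ of $\Psi'$ satisfies
\begin{equation}\label{weight}
\int\psi\,(u^2+h)\le C\int\psi\rho_2 .
\end{equation}

\begin{lem}\label{loc}
{\rm(i)} There is $K>1$ such that $\int_{|x|>(K-1)t}(u^2+h)\,dx\to0$ and $\Theta(t,Kt)\to\Theta_\infty$.

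{\rm(ii)} Let $0<\delta<\sigma$. There are $\eta_0,\kappa,C>0$ with the following property. If $|u|\le\eta\le\eta_0$ on $\{t_1\le t\le t_2,\ |x-\sigma t|\le\delta t\}$, then
\begin{gather}
\Bigl[\int\Psi(x-\sigma t)\rho_2\,dx\Bigr]_{t_1}^{t_2}\le Ce^{-\kappa t_1},\label{monE}\\
\Bigl|\Bigl[\int\Psi(x-\sigma t)\rho_3\,dx\Bigr]_{t_1}^{t_2}\Bigr|\le C\bigl(\eta+e^{-\kappa t_1}+D_2(\{t\ge t_1\})\bigr).\label{monF}
\end{gather}
\end{lem}
\pf (i) By \eqref{cubic} and \eqref{weight}, there is $K_0$ such that $\int\Psi(x-R-K_0t)\rho_2$ is nonincreasing for every $R$. Letting $R\to\infty$, we find $\int_{x>(K_0+1)t}g^2\to0$. With \eqref{id3} and the mirror symmetry, this gives the first claim for $K=K_0+3$.

Consequently the average of $\int_0^th(s,x)\,ds$ over $x\in[(K-1)t,Kt]$ tends to $0$. So $\Theta(t,x(t))\to\Theta_\infty$ for some $x(t)$ in this interval. By \eqref{small}, $\Theta(t,\cdot)$ is within $o(1)$ of a nondecreasing function on $[0,+\infty]$. The second claim follows.

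(ii) Let $\psi=\Psi'(x-\sigma t)$. Where $|x-\sigma t|\le\delta t/2$ we have $\sqrt h\le\eta+Ce^{-\delta t/4}$, and elsewhere $\psi\le e^{-\delta t/4}$. By \eqref{cubic} and \eqref{weight},
$$\int\psi\,(|j_2|+|\rho_3|+|j_3|)\le C\eta\int\psi\rho_2+Ce^{-\delta t/4}.$$
For small $\eta_0$ this gives $\frac d{dt}\int\Psi(x-\sigma t)\rho_2\le-\frac\sigma2\int\psi\rho_2+Ce^{-\delta t/4}$. We obtain \eqref{monE} and $\int_{t_1}^{t_2}\!\int\psi\rho_2\le C$. The third balance law then gives \eqref{monF}. \qed

\begin{lem}\label{limit}
Let $t_n\to\infty$ and $x_n\in\R$. A subsequence of $u(t_n+\cdot,x_n+\cdot)$ converges locally uniformly on $\R^2$ to a Lipschitz solution $U$, called a {\rm limit solution}. Its Lipschitz constant and $\sup_t\|U(t)\|_{L^1}$ are bounded independently of the sequences. We have $U=0$ if $(x_n)$ is bounded, $U\in\W$ if $x_n\to+\infty$, and $\check U\in\W$ if $x_n\to-\infty$.
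\end{lem}
\pf The local $BV$ bounds give convergence in $C(\R;L^1_{loc})$ to a weak solution with $U_x\le C$. Since $D_2$ is finite, all entropy productions of $U$ vanish. So $U(-t,-x)$ is also an entropy solution, and Oleinik's estimate gives $U_x\ge-C$. Thus $U$ is Lipschitz, and the one-sided bound in \eqref{bounds} makes the convergence locally uniform. The other claims follow from \eqref{split} and Proposition \ref{sort}. \qed

\begin{lem}\label{prof}
Let $t_n\to\infty$. After extraction there are at most countably many nonzero limit solutions $U^j$ ({\rm profiles}), with centers $x_n^j$, such that $|x_n^i-x_n^j|\to\infty$ for $i\ne j$, $x_n^j/t_n\to\xi_j\in[-K,K]$, and
\begin{equation}\label{dec}
\lim_{J\to\infty}\limsup_{n\to\infty}\Bigl\|u(t_n)-\sum_{j\le J}U^j(0,\cdot-x_n^j)\Bigr\|_{L^2\cap L^\infty}=0 .
\end{equation}
Any nonzero limit solution along $(t_n)$ can be taken as one of the profiles. If $\rho$ is one of $j_1,\rho_2,j_2,\rho_3$, then
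\begin{equation}\label{dec2}
\rho[u(t_n)]-\sum_j\rho[U^j(0)](\cdot-x_n^j)\to0\quad\mbox{in }L^1 .
\end{equation}
Finally, let $J_+=\{j:x_n^j\to+\infty\}$. For every bounded, continuous, nondecreasing $\phi\ge0$,
\begin{equation}\label{mass}
\liminf_{n\to\infty}\int_0^\infty\phi(x/t_n)\rho_1(t_n,x)\,dx\ge\sum_{j\in J_+}\phi(\xi_j)M(U^j).
\end{equation}
\end{lem}
\pf Suppose that $J$ profiles have been chosen. Let $a_J$ be the supremum of $\|U(0)\|_{L^\infty}$ over the limit solutions, along subsequences, whose centers diverge from the previous ones. If $a_J=0$, stop. Otherwise choose $U^{J+1}$ with norm at least $a_J/2$, and with centers tending to $+\infty$ or to $-\infty$. Then extract diagonally.

By \eqref{split}, $\sum_j\|U^j(0)\|_{L^1}\le C$. With the uniform Lipschitz bound this forces $a_J\to0$. The remainder $r$ in \eqref{dec} satisfies $\limsup_n\|r\|_{L^\infty}\le a_J$. Since $\|r-u_2\|_{L^1}\le C$,
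$$\|r\|_{L^2}^2\le C\|r\|_{L^\infty}+\|r\|_{L^2}\|u_2\|_{L^2}.$$
This proves \eqref{dec}. The bound on $\xi_j$ comes from Lemma \ref{loc}. The maps $u\mapsto\rho[u]$ are continuous quadratic or cubic maps from $L^2\cap L^\infty$ to $L^1$, and the cross terms between different profiles tend to $0$. This gives \eqref{dec2}.

By \eqref{small}, and an integration by parts on $(b,\infty)$, the integral in \eqref{mass} equals $2\int_0^b\phi(x/t_n)v_+\,dx+o(1)$. Also $v_+1_{(0,b)}-v\to0$ in $(L^1+L^2)(0,\infty)$. Fatou's lemma around each center gives \eqref{mass}. \qed

\subsection{Resolution for most times}

The distance to a solitary wave will be measured by
$$B(u)=\int_\R S\,\tg^2\,dx .$$
If $u\in L^2$ is continuous and $B(u)=0$, then $u$ is a translate of some $\varphi_c$. Indeed, if $u\ne0$, there is $z\in\R$ such that $g=0$ on $(-\infty,z)$ and $\tg=0$ on $(z,\infty)$. By \eqref{id2} and its mirror image, $u_x=u$ to the left of $z$ and $u_x=-u$ to its right. Note that then $c=6v(z)$.

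\begin{lem}\label{edge}
Let $U\in\W$, $U\ne0$.

{\rm(i)} We have $g\ge0$, and hence $U\le k$.

{\rm(ii)} If a characteristic is bounded above as $t\to+\infty$, then $S=0$ along it.

{\rm(iii)} If $S$ vanishes somewhere, then $\{S=0\}=\{x\le y(t)\}$ for a characteristic $y$, which we call the {\rm edge} of $U$. The function $a(t)=6v(t,y(t))$ satisfies $\dot a=-\tp(t,y(t))$. If $\dot a(t)=0$, then $U(t)=\varphi_{a(t)}(\cdot-y(t))$.
\end{lem}
\pf By \eqref{key}, $G=e^yg$ satisfies $\dot G\ge\frac12e^{-y}G^2$ along each characteristic. Integrating the derivative of $1/G$, we get
\begin{equation}\label{ric}
g(t_0)>0\ \Longrightarrow\ \int_{t_0}^{\infty}e^{-y}dt<\infty,\qquad
g(t_0)<0\ \Longrightarrow\ \int_{-\infty}^{t_0}e^{-y}dt<\infty .
\end{equation}
By symmetry, $\tg(t_1)>0$ implies $\int_{-\infty}^{t_1}e^ydt<\infty$.

Suppose that $g(t_0)<0$. Since $e^y+e^{-y}\ge2$, we must have $\tg\le0$ along $y$ at all times. Also $g<0$ for $t\le t_0$. Then $\dot y=6v-\frac12(g+\tg)\ge0$ for $t\le t_0$, which contradicts \eqref{ric}. This proves (i). In the situation of (ii), \eqref{ric} and (i) give $g\equiv0$ along the characteristic, so $p\equiv0$ by \eqref{key}.

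For (iii), let $y$ be any characteristic and $\gamma(t)=\sup_{x\le y(t)}g(t,x)$. Along the characteristics to the left of $y$ we have $|\dot g|\le C\gamma$. By Gronwall's lemma, $\gamma$ vanishes at all times or at none. So $\{S=0\}$ is invariant under the flow. Its time sections are closed left half-lines, different from $\R$ because $E(U)>0$. On the edge $p=0$, so $\dot a=-\tp$. If $\tp=0$ as well, then $g=0$ to the left of $y(t)$ and $\tg=0$ to its right. \qed

\begin{pro}\label{mean}
We have $\displaystyle\frac1T\int_0^TB(u(t))\,dt\to0$ as $T\to\infty$.
\end{pro}
\pf It suffices to treat averages over $[T,2T]$. In this proof we set $u(t)=u(1)$ for $t\le1$. Let $X$ be the closure in $C(\R;L^1_{loc})$ of the translates $\tau_{t,x}u=u(t+\cdot,x+\cdot)$. It is a compact metrizable space on which $\R^2$ acts continuously. On the locally compact space $X\setminus\{0\}$ consider the measures
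$$\nu_T=\frac1T\int_T^{2T}\!\!\int_\R\delta_{\tau_{t,x}u}\,dx\,dt .$$
The positive continuous function $U\mapsto\iint e^{-|t|-|x|}U^2$ has bounded $\nu_T$-integrals. So any sequence $T\to\infty$ has a subsequence along which $\nu_T$ converges vaguely to a Radon measure $\nu$. This measure is invariant under all translations, and its support consists of nonzero limit solutions.

Put $\lambda(t,x)=\int e^{-|x-s|}|U(t,s)|\,ds$. For $U=u$ and $\delta>0$, \eqref{split} gives
$$\int(\lambda-\delta)_+\,dx\le2\|u_1\|_{L^1}+C\delta^{-1}\|u_2\|_{L^2}^2 .$$
Letting $T\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}\label{finite}
\int\lambda(0,0)\,d\nu<\infty .
\end{equation}
We claim that $B(U(0))=0$ for $\nu$-a.e. $U$. By symmetry we may restrict $\nu$ to the invariant set $\W$.

\medskip\noindent{\it Almost every $U$ has an edge.} By invariance in time, \eqref{kato} and \eqref{finite},
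$$\int h(0,0)\Bigl(\int_\R\lambda(t,0)\,dt\Bigr)d\nu=\int\lambda(0,0)\Bigl(\int_\R h(-t,0)\,dt\Bigr)d\nu<\infty .$$
Since $h(0,0)>0$, the function $\lambda(\cdot,0)$ is integrable for a.e. $U$. On $0\le x\le1$ we have $U\le k\le C\lambda(t,0)$. So for large $t_0$ the characteristic issued from $(t_0,0)$ never reaches $x=1$ afterwards, and Lemma \ref{edge} provides an edge.

\medskip\noindent{\it The amplitude of the edge is constant.} Write $a_t(U)$ for the function $a(t)$ of Lemma \ref{edge}. It is bounded, nonnegative and invariant under translations in $x$. It is Borel, because the position of the edge is upper semicontinuous in $U$. Also $a_1=a_0\circ\tau_{1,0}$.

Let $q=e^{-|\cdot|}*g^2$. Then $0<q\le C\lambda$, and $Q(U)=\int q(t,x)\,dx=\frac23E(U)$ does not depend on $t$. Using invariance first in $t$ and then in $x$,
\begin{align*}
\int a_0\,q(0,0)\,d\nu&=\int a_1\,q(1,0)\,d\nu=\int\!\!\int_\R\frac{a_1}Q\,q(1,0)\,q(0,x)\,dx\,d\nu\\
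&=\int\!\!\int_\R\frac{a_1}Q\,q(1,-x)\,q(0,0)\,dx\,d\nu=\int a_1\,q(0,0)\,d\nu .
\end{align*}
These integrals are finite by \eqref{finite}. As $a_1\le a_0$, we get $a_1=a_0$ a.e. Hence $\dot a(0)=0$, and Lemma \ref{edge} proves the claim.

\medskip
The function $\beta(U)=\int_0^1S\tg^2(0,x)\,dx$ is continuous on $X$ and vanishes $\nu$-a.e. It is bounded by $Ch(0,0)^2$, and $\int h(0,0)\,d\nu_T\le C$. So the set $\{h(0,0)<\delta\}$ contributes at most $C\delta$ to $\int\beta\,d\nu_T$. Its complement is compact in $X\setminus\{0\}$. Therefore
$$\frac1T\int_T^{2T}B(u(t))\,dt=\int\beta\,d\nu_T\to0 .$$
\qed

\subsection{Virial identity and rigidity}\label{secrig}

For $\xi\in\R$ set
$$P_\xi=F-2\xi E+\xi^2M,\qquad\mbox{so that}\qquad P_\xi(\varphi_c)=c(c-\xi)^2 .$$

\begin{pro}\label{virial}
Every decomposition given by Lemma \ref{prof} satisfies
$$\sum_{j\in J_+}P_{\xi_j}(U^j)\le0 .$$
\end{pro}
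\pf Let $\theta(t,x)=\min(x_+/t,K)$. By \eqref{dec2} and \eqref{mass}, it suffices to show that
$$A_3(t)=\int_0^\infty\rho_3,\qquad A_2(t)=\int\theta\rho_2,\qquad A_1(t)=\int\theta^2\rho_1$$
have a common limit as $t\to\infty$.

We have $\int_0^1|j_3|\,dx\le Ch(t,0)$, which is integrable in time, and $D_3$ is finite. Testing the third balance law with $\min(x_+,1)$, and using the local decay of $u$, we see that $A_3$ has a limit $H$.

Next consider the bounded functions
$$R_2(t)=\int_0^\infty(j_2-\rho_3),\qquad R_1(t)=\int\theta\,(j_1-\rho_2).$$
For the traveling wave $\varphi_c$ we have $j_i=c\rho_i$, so $\int j_1=\int\rho_2$ and $\int j_2=\int\rho_3$. If $t_n\to\infty$ and $B(u(t_n))\to0$, all the profiles are solitary waves at time $0$, and \eqref{dec2} gives $R_i(t_n)\to0$. By Proposition \ref{mean}, $\frac1T\int_0^T|R_i|\,dt\to0$.

The second balance law and Lemma \ref{loc}(i) now give
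\begin{align*}
TA_2(T)&=\int_0^T\Bigl(\int_0^{Kt}j_2+K\int_{Kt}^\infty\rho_2\Bigr)dt-\int_{\{t\le T\}}t\theta\,dD_2\\
&=\int_0^T(A_3+R_2)\,dt+o(T).
\end{align*}
Here the dissipation term is $o(T)$ because $D_2$ is finite. So $A_2\to H$. In the same way,
$$\frac d{dt}(t^2A_1)=2\int_0^{Kt}xj_1+4K^2t\bigl(\Theta_\infty-\Theta(t,Kt)\bigr)=2t\bigl(A_2+R_1+o(1)\bigr),$$
and $A_1\to H$. \qed

\begin{pro}\label{rigid}
Let $U\in\W$, $U\ne0$, and $\xi\in\R$. Then $P_\xi(U)\ge0$. If $P_\xi(U)=0$, then $\xi>0$ and $U(0)$ is a translate of $\varphi_\xi$.
\end{pro}
\pf We apply the preceding results to the sorted solution $U$. Its profiles have $v\ge0$, so their indices all belong to $J_+$. By the conservation laws, \eqref{dec2} and \eqref{mass}, every decomposition of $U$ contains at least one profile and satisfies
\begin{equation}\label{super}
P_\xi(U)\ge\sum_jP_\xi(U^j).
\end{equation}
By Proposition \ref{mean} we can choose $t_n$ with $B(U(t_n))\to0$. The right side is then $\sum_jc_j(c_j-\xi)^2$ with all $c_j>0$. So $P_\xi(U)\ge0$, and equality forces $\xi>0$.

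Assume now that $P_\xi(U)=0$, and take any decomposition of $U$. The inequality just proved applies to each $U^j$. With \eqref{super} and Proposition \ref{virial} it gives
\begin{equation}\label{zero}
P_\xi(U^j)=P_{\xi_j}(U^j)=0\qquad\mbox{for all }j .
\end{equation}
The quadratic polynomial $s\mapsto P_s(U^j)$ is nonnegative with positive leading coefficient, so it has at most one zero. Thus $\xi_j=\xi$. As the sequence $(t_n)$ was arbitrary,
$$\sup_{x\le3\xi t/4}|U(t,x)|+\int_{x\le3\xi t/4}g^2\,dx\to0\qquad(t\to+\infty).$$
Apply \eqref{monE} with $\sigma=\xi/2$, $\delta=\xi/4$, $t_1=t$ and $t_2\to\infty$. Since $E$ is conserved, we get
$$\int\bigl(1-\Psi(x-\xi t/2)\bigr)\rho_2\,dx\le Ce^{-\kappa t}.$$
By \eqref{id3}, $U\le k\le Ce^{-\kappa't}$ for $x\le\xi t/3$, with some $\kappa'>0$. So for large $t_0$ the characteristic issued from $(t_0,\xi t_0/4)$ stays bounded above. By Lemma \ref{edge}, $U$ has an edge $y$, and $y(t_0)\ge\xi t_0/4$ for all large $t_0$.

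The amplitude $a$ of the edge is bounded and nonincreasing. Hence it has limits $a(-\infty)\ge a(+\infty)$, and $\int_\R\tp(t,y(t))\,dt<\infty$. On the edge $\dot y=a-\tg/2$, so $y(t)/t\to a(+\infty)$. Thus $a(+\infty)\ge\xi/4>0$.

Choose $t_n\to+\infty$ with $\tp(t_n,y(t_n))\to0$. A limit solution centered at $(t_n,y(t_n))$ has $S=\tilde S=0$ at the origin, so it equals $\varphi_{a(+\infty)}$ at time $0$. By \eqref{zero}, $a(+\infty)=\xi$. The conclusion \eqref{zero} also holds for the profiles of $U(-t,-x)$. Taking $t_n\to-\infty$ and using $a(-\infty)>0$, we therefore get $a(-\infty)=\xi$ as well. So $a\equiv\xi$, and Lemma \ref{edge}(iii) concludes the proof. \qed

\subsection{End of the proof of Theorem \ref{main}}

We return to the solution $u$ of Theorem \ref{main}. Apply Propositions \ref{virial} and \ref{rigid} to $u$ and to $\check u$. After a bounded shift of the centers, every decomposition then satisfies
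\begin{equation}\label{peak}
U^j(0)=\varphi_{c_j},\qquad c_j=\lim_nx_n^j/t_n\ne0,\qquad\sum_j|c_j|\le C .
\end{equation}
It remains to show that the family $(c_j)$ does not depend on the sequence $(t_n)$. By symmetry we consider only positive velocities.

Define signed measures $\mu_t$ on $(0,\infty)$ by $\int\phi\,d\mu_t=\int_0^\infty\phi(x/t)\rho_3\,dx$. By \eqref{dec2} and \eqref{peak}, each vague limit point as $t\to\infty$ has the form $\sum_{c_j>0}c_j^3\delta_{c_j}$. Fix $\ep>0$. The number of atoms in $(\ep,\infty)$ is at most $C/\ep$. Choose a limit point $\mu=\lim\mu_{t_n}$ for which this number is maximal. Let these atoms be $s_1,\dots,s_d$, with weights $N_is_i^3$, $N_i\in\mathbb N$. We show that all limit points agree with $\mu$ on $(\ep,\infty)$. This is clear if $d=0$.

Take $\delta>0$ so small that the intervals $[s_i-4\delta,s_i+4\delta]$ are disjoint and contained in $(\ep,\infty)$, and that
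\begin{equation}\label{integer}
N\in\mathbb N,\quad|s-s_i|\le\delta,\quad Ns^3=N_is_i^3\quad\Longrightarrow\quad s=s_i .
\end{equation}
Let $\phi_i\ge0$ be continuous, supported in the $i$th interval and equal to $1$ on $[s_i-3\delta,s_i+3\delta]$. Put
$$\Delta(\mu')=\sum_{i=1}^d\Bigl(\Bigl|\int\phi_i\,d\mu'-N_is_i^3\Bigr|+\Bigl|\int\phi_i(s)|s-s_i|\,d\mu'(s)\Bigr|\Bigr).$$
Then $\Delta(\mu_t)$ is continuous in $t$, and $\Delta(\mu_{t_n})\to0$. Suppose that $\Delta(\mu_t)$ does not tend to $0$. For some $\gamma\in(0,\ep^3\delta)$ and all large $n$, there is then a first time $t_n'>t_n$ with $\Delta(\mu_{t_n'})=\gamma$.

A limit point with $\Delta\le\gamma$ has no atom in $Z=\bigcup_i\{\delta\le|s-s_i|\le3\delta\}$. By \eqref{peak}, it follows that
$$\sup\{|u(t,x)|:\ t_n\le t\le t_n',\ x/t\in Z\}\to0 .$$
Let $\mu'$ be a limit point of $\mu_{t_n'}$. Estimate \eqref{monF} on $[t_n,t_n']$, with $\sigma=s_i\pm2\delta$, gives
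$$\mu'\bigl((s_i-\delta,s_i+\delta)\bigr)=N_is_i^3\qquad(i=1,\dots,d).$$
So each of these intervals contains an atom of $\mu'$. By the maximality of $d$ it contains exactly one, and $\mu'$ has no other atom in $(\ep,\infty)$. Then \eqref{integer} gives $\Delta(\mu')=0$, whereas $\Delta(\mu')=\gamma$. This is a contradiction.

Hence $\Delta(\mu_t)\to0$. Every limit point therefore has the atoms $s_i$ with weights $N_is_i^3$, and by maximality no others in $(\ep,\infty)$. Since $\ep$ is arbitrary, the velocities and their multiplicities are independent of $(t_n)$.

Fix an enumeration $(c_j)_{j\ge1}$ of this family, and consider the infimum over all $(x_j)$ of
$$\Bigl\|u(t)-\sum_j\varphi_{c_j}(\cdot-x_j)\Bigr\|_{L^2\cap L^\infty}+\sum_j2^{-j}\Bigl(\min\bigl(1,|x_j/t-c_j|\bigr)+\sum_{i<j}e^{-|x_i-x_j|}\Bigr).$$
By \eqref{dec} and \eqref{peak}, it tends to $0$ along a subsequence of any sequence $t_n\to\infty$. So it tends to $0$ as $t\to\infty$. Choosing $(x_j(t))$ within $1/t$ of the infimum gives \eqref{res} and \eqref{pos}. \qed

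\section{Proof of the corollaries}\label{cors}

\noindent{\it Proof of Corollary \ref{stab}(i).} By \eqref{mass} with $\phi=1$ and \eqref{lower}, the velocities of any solution satisfy
\begin{equation}\label{budget}
\sum_{c_j>0}c_j\le2(\Theta_\infty-\Theta_*)\le2\sup_xY(x),\qquad Y(x):=\int_x^\infty v(0,s)\,ds+C_0\omega(x).
\end{equation}
Let $Y$ be associated with $u_0$. It is bounded and tends to $0$ at $+\infty$. Take $A=8\sup|Y|$ and $0\le\chi\in C_c^\infty((2,3))$ with $\int\chi=1$, and put $w_L=-AL^{-1}\chi(\cdot/L)$. Then $\|w_L\|_{H^s}\to0$ as $L\to\infty$.

The function $(4-\partial_x^2)^{-1}w_L$ is nonpositive, and its integral over $(L,\infty)$ is at most $-A/8$. Adding $w_L$ to $u_0$ increases $\omega$ by at most $C/L$. So the function $Y_L$ associated with $u_0+w_L$ satisfies $Y_L\le C/L$ on $(-\infty,L]$, and $Y_L\le Y+C/L$ on $[L,\infty)$. For large $L$, \eqref{budget} gives $\sum_{c_j>0}c_j\le\ep$, and \eqref{res} yields the claim. Trains made only of antipeakons are treated by symmetry. \qed

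For the two remaining statements, assume that $u_0$ is a multiple, possibly zero, of $e^{-x}$ on $(R,\infty)$. Then $\tg(0,\cdot)=0$ there, and $g(0,x)\ge-\kappa_0e^{-x}$ on $\R$ for some $\kappa_0\ge0$. By \eqref{key},
\begin{equation}\label{gexp}
g(t,x)\ge-\kappa_0e^{-x}\qquad\mbox{for all }t\ge0 .
\end{equation}
Let $z(t)$ be the forward generalized characteristic issued from $(0,R+1)$, see \cite{Da}. It is Lipschitz, $\dot z=\frac12(u(z-)+u(z+))$ a.e., and no characteristic crosses it. The Gronwall argument of Lemma \ref{edge}, applied to $\sup_{x>z(t)}|\tg|$, shows that $\tg=0$ to the right of $z(t)$. Hence
\begin{equation}\label{amp}
a(t):=6v(t,z(t))=2\Theta_\infty-\Gamma(t,z(t))=\int_{z(t)}^\infty g\,dx\ \ge\ -\kappa_0e^{-z(t)} .
\end{equation}
Average $\Gamma$ over $[z,z+\delta]$, use \eqref{time}, and let $\delta\to0$. Since $\dot z-u(z+)=\frac12(g(z+)-g(z-))$, we obtain
\begin{equation}\label{front}
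\dot a=\tfrac12g(z-)g(z+)+\tfrac32S(z)\ \ge\ \tfrac32S(z)-\kappa_0e^{-z}|g(z+)| .
\end{equation}
The inequality uses $g(z+)\ge g(z-)$ and \eqref{gexp}.

\medskip\noindent{\it Proof of Corollary \ref{emit}.} For $x>0$ we have $\Theta(0,x)=\Theta_\infty+O(e^{-2x})$ and $h(t,x)\ge e^{-x}h(t,0)$. So $\Theta(1,x)<\Theta_\infty$ for large $x$, and $M_+:=2(\Theta_\infty-\Theta_*)>0$. Since $\tilde\Gamma=2\Theta_\infty$ to the right of $z(t)$, while $\tilde\Gamma\to2\Theta_*$ locally, we have $z(t)\to+\infty$.

Suppose that no $c_j$ is positive. Then $\sup_{x\ge0}|u(t,x)|\to0$, so $a$, $\dot z$ and $g(z+)$ tend to $0$. By \eqref{amp}, $\int_0^zg\,dx\to M_+$. By the Cauchy-Schwarz inequality, $e^zS(z)\ge(\int_0^zg\,dx)^2$. So \eqref{front} gives $\dot a\ge M_+^2e^{-z}$ for large $t$. Since $a\to0$ and $\dot z\to0$,
$$-e^{z(t)}a(t)\ge M_+^2\int_t^\infty e^{z(t)-z(s)}\,ds\longrightarrow+\infty .$$
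This contradicts \eqref{amp}. The mirror image gives a negative velocity. \qed

\noindent{\it Proof of Corollary \ref{stab}(ii).} Let $\delta\le1$. Constants now depend only on $c$ and $R$. The peakon has $g\ge0$, so we may take $\kappa_0=C\delta$. Then \eqref{front} gives $\dot a\ge-C\delta e^{-z}$. As in \cite{CS,LL}, expanding the quadratic form $E$ gives
\begin{equation}\label{dist}
E\bigl(u(t)-\varphi_c(\cdot-z(t))\bigr)=E(u(t))+c^2-2c\,a(t)\le2c\bigl(c-a(t)\bigr)+C\delta .
\end{equation}

Fix a small $\gamma>0$. When $w=0$ we have $z(t)-ct\to0$, so $a(T)>c-\gamma$ and $z(T)>0$ for some $T\ge1$. By Theorem \ref{wp}, \eqref{bounds} and \eqref{interp}, as $\delta\to0$ the solution converges to the peakon in $C([0,T];L^2)$, and uniformly on $[\tau,T]\times\R$ for each $\tau>0$. Since the peakon is Lipschitz, the curves $z$ converge as well. So the two inequalities at time $T$ persist for small $\delta\le\gamma$.

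For $t\ge T$, as long as $a\ge c-2\gamma$, \eqref{dist} and \eqref{interp} give
$$\|u(t)-\varphi_c(\cdot-z(t))\|_{L^\infty}\le C\gamma^{1/3}.$$
Thus $\dot z\ge c/2$, and therefore $a\ge c-\gamma-C\delta$. If $C\delta<\gamma$, continuity shows that $a\ge c-2\gamma$ for all $t\ge T$. The conclusion follows from \eqref{dist}. \qed

\end{document}
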